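\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Rh}{\widehat{\mathbb R}}
\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Mob}{Mob}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Arbitrary Subgroups and the Critical Case]{Discrete Components of Complementary Series: Arbitrary Subgroups and the Critical Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

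\begin{abstract}
We decompose the restriction of every complementary series representation of $O(n,1)$ to every non-elementary closed subgroup. It is an explicit finite sum of irreducible representations, plus a part contained in a multiple of the regular representation. For discrete subgroups of $SO_0(n,1)$ we determine this part exactly.

We also decide, for every non-tempered irreducible unitary representation of $SO_0(n,1)$ and every non-elementary discrete subgroup, whether there is a discrete component. At the critical parameter the answer is rigid: the representation must be an end of a complementary series, and the limit set must be a round sphere.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Cowling and Steger \cite{CS}, an irreducible unitary representation of $SO_0(n,1)$ which is not square integrable stays irreducible on every lattice. On $SO(n-1,1)$ the behaviour is quite different. Speh and Venkataramana \cite{SV} proved that the complementary series of $SO(n,1)$ induced from $\wedge^i$, with parameter
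\[\frac1{n-1}<u<1-\frac{2i}{n-1},\]
contains discretely a complementary series of $SO(n-1,1)$. They also proved that the cohomological representation $A_i(n)$ contains $A_i(n-1)$ discretely.

Discrete components for spherical representations were studied further in \cite{KS,Zh}. M\"ollers and Oshima \cite{MO} found the full branching law to symmetric subgroups in the spherical case. Weiske \cite{We} found it for $\wedge^i$ and the subgroup $O(n-1,1)$. In another direction, Boucher \cite{Bo} and Boyer and Picaud \cite{BP} constructed analogues of the spherical complementary series on the limit sets of convex cocompact and hyperbolic groups, and proved them irreducible.

In this paper the subgroup is arbitrary. The bound $u>1/(n-1)$ then becomes a comparison with its critical exponent, and we settle all cases of this comparison, including equality.

We now state the main theorem. Put $d=n-1$ and $M=O(d)\times\{\pm1\}$. We write $\pi(\tau,s)$ for the complementary series of $O(n,1)$ induced from a representation $\tau$ of $M$, with matrix coefficients decaying like $e^{-s|g|}$. Here $0<s<d/2$, and $|g|$ is the hyperbolic displacement of a base point. In the notation of \cite{SV}, $2s=(n-1)(1-u)$.

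Let $L$ be a closed subgroup which is non-elementary: it fixes no point of the closed hyperbolic ball and preserves no pair of boundary points. Its critical exponent $\delta$ is the abscissa of convergence of $\int_Le^{-a|g|}dg$. Conjugate $L$ so that the smallest sphere containing its limit set is $\R^m\cup\{\infty\}$. Let $M_L$ be the intersection of $M$ with the Zariski closure of $L$; it acts on the normal space $\C^{d-m}$. Call a representation of $L$ \emph{subregular} if it is contained in a multiple of $L^2(L)$.

\begin{theorem}\label{main}
For every complementary series $\pi(\tau,s)$ and every non-elementary closed subgroup $L$,
\[\pi(\tau,s)|_L\simeq\rho\ \oplus\bigoplus_{0\le j<\frac\delta2-s}\ \bigoplus_{\tau'\in\widehat{M_L}}[\tau\otimes\Sym^j\C^{d-m}:\tau']\;\sigma_L(\tau',s+j).\]
Here $\rho$ is subregular, and the $\sigma_L(\tau',s+j)$ are irreducible, non-tempered and pairwise inequivalent.
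\end{theorem}

\begin{remark}
For $L=SO(n-1,1)$ we have $\delta=m=n-2$, and $\sigma_L(\tau',s)$ is the complementary series of $L$ with these data. The inequality $2s<\delta$ reads $u>1/(n-1)$. So the main theorem of \cite{SV} is the term $j=0$, $\tau'=\wedge^i$.
\end{remark}

The inequality on $j$ is strict: a complementary series produces no such component at $2s=\delta$. This fails at the ends of the complementary series, as the inclusion $A_i(2i+1)\subset A_i(2i+2)$ of \cite{SV} shows. Our second theorem says that, for discrete subgroups, round spheres account for all such failures.

\begin{theorem}\label{critical}
Let $\pi$ be a non-trivial, non-tempered irreducible unitary representation of $SO_0(n,1)$, with decay exponent $s$. Let $\Gamma$ be a non-elementary discrete subgroup. Then $\pi|_\Gamma$ has an irreducible subrepresentation if and only if one of the following holds.
\begin{enumerate}
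\item $\delta>2s$.
\item $\delta=2s$, $\pi$ is an end of a complementary series, the limit set of $\Gamma$ is a round sphere of dimension $2s$, and $\sum_\Gamma e^{-\delta|\gamma|}=\infty$.
\end{enumerate}
In every other case $\pi|_\Gamma$ is subregular.
\end{theorem}

For discrete groups we also identify $\rho$, so that Theorem \ref{main} is a complete branching law.

\begin{theorem}\label{regular}
Let $L=\Gamma$ be a discrete subgroup of $SO_0(n,1)$ in Theorem \ref{main}. Then either $\rho=0$ or $\rho\simeq\ell^2(\Gamma)^{\oplus\infty}$. We have $\rho=0$ exactly when the compactly supported measures carried by the conical limit set, with $\mu(B(x,r))\lesssim r^\beta$ for some $\beta>2s$, span a dense subspace of the Sobolev space $\dot H^{s-d/2}(\R^d)$.
\end{theorem}

One question is left open. For an end of a complementary series and a subgroup which is not Zariski dense, Theorem \ref{critical} decides whether discrete components exist, but we do not list them all.

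The proofs proceed as follows.

(1) When $\delta>2s$, certain measures on the limit set are vectors of the representation. We compute the commutant on their span from the boundary asymptotics of matrix coefficients, in the spirit of Bader and Muchnik \cite{BM}. A Hardy inequality controls the orthogonal complement.

(2) When $\delta=2s$, we modify a given vector, one scale at a time, so as to decrease its $L^2$ norm for the Patterson--Sullivan measure. This produces vectors with square integrable coefficients, unless the measure satisfies a differential equation. Elliptic regularity then forces it to be smooth on a round sphere.

(3) The normal derivatives $\Sym^j$ come from restriction to the sphere spanned by the limit set. The idea of obtaining discrete components from a submanifold is that of \cite{Ne} and \cite{SV}.

\section{Preliminary Results and Notation}

\subsection{The group $G$; Iwasawa and Bruhat decompositions}
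Let $\Rh^d=\R^d\cup\{\infty\}$ be the boundary of the upper half space, with base point $o=(0,1)$. Let $\Mob(d)\subset O(d+1,1)$ be the M\"obius group. We work with
\[G=\Mob(d)\times K_0,\qquad M=O(d)\times K_0,\]
where the compact Lie group $K_0$ acts trivially on $\Rh^d$. The case $K_0=\{\pm1\}$ is $O(n,1)$. The stabiliser $G_m=\Mob(m)\times O(d-m)\times K_0$ of $\Rh^m$ is a group of the same kind.

The derivative of $g$ at $x$ is $|g'(x)|$ times an orthogonal matrix. This matrix and the $K_0$-component of $g$ form an element $\theta(g,x)\in M$. Let $R_x$ be the reflection in $x^\perp$, and $K$ the stabiliser of $o$. Put $|g|=\dist(o,go)$. We have
\begin{equation}\label{distance}
e^{\dist((x,t),(x',t'))}\asymp(t^2+t'^2+|x-x'|^2)/tt'.
\end{equation}

Write $go=(x_g,t_g)$. Then $g=b_gk_g$ with $b_g(y)=x_g+t_gy$ and $k_g\in K$. If $g\infty\ne\infty$, then
\[gy=\xi_g+\lambda_g\theta_g\frac{y-\eta_g}{|y-\eta_g|^2},\quad|g'(y)|=\frac{\lambda_g}{|y-\eta_g|^2},\quad\theta(g,y)=\theta_gR_{y-\eta_g},\]
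with $\lambda_g>0$ and $\theta_g\in M$. Passing to $g^{-1}$ exchanges $\xi_g$ and $\eta_g$, keeps $\lambda_g$, and inverts $\theta_g$. Moreover $t_g=\lambda_g/(1+|\eta_g|^2)$ and $|x_g-\xi_g|=t_g|\eta_g|$.

Let $\cC_A(x)=\{(y,t):|y-x|<At,\ t<1/2\}$ be the cone over $x$, and $\cC_A(E)=\bigcup_{x\in E}\cC_A(x)$. If $go$ and $g^{-1}o$ lie in $\cC_A(E)$ with $E$ bounded, the formulas above show that $\xi_g,\eta_g$ are bounded, and that
\[\lambda_g\asymp t_g\asymp e^{-|g|},\qquad|x_g-\xi_g|\lesssim\lambda_g.\]
A family of points is \emph{sparse} if hyperbolic unit balls contain boundedly many of them.

\subsection{The representations $\pi(\tau,s)$}
Let $(\tau,W)$ be a finite dimensional unitary representation of $M$. Let $0<s<d/2$ and $\alpha=d/2-s$. The group acts on $W$-valued \emph{densities} $v$ and \emph{potentials} $F$ by
\begin{align*}
(gv)(gx)&=|g'(x)|^{s-d}\tau(\theta(g,x))v(x),\\
(gF)(gx)&=|g'(x)|^{-s}\tau(\theta(g,x))F(x).
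\end{align*}
The pairing $(F,v)=\int(F(x),v(x))dx$ is invariant. Let $V$ be the space of densities $v$ such that $kv$ is smooth on $\R^d$ for all $k\in K$. For these, $|kv(x)|\lesssim(1+|x|^2)^{s-d}$ uniformly in $k$.

Fix an invertible Hermitian $J\in\End_M(W)$, and put
\[\cK(x)=|x|^{-2s}J\tau(R_x),\qquad F_v=\cK*v,\qquad\langle v,w\rangle=(F_v,w).\]
This Knapp--Stein form is invariant, because
\begin{equation}\label{cov}
\begin{split}
|gx-gy|^2&=|g'(x)||g'(y)||x-y|^2,\\
R_{gx-gy}&=\theta(g,x)R_{x-y}\theta(g,y)^{-1}.
\end{split}
\end{equation}
On the unit sphere $\cK$ is a finite sum of even spherical harmonics. Hence $\widehat\cK(\zeta)=|\zeta|^{-2\alpha}\kappa(\zeta)$, where $\kappa$ is Hermitian, even, homogeneous of degree $0$ and $M$-equivariant. Also $P(\zeta)=|\zeta|^{2\ell}\kappa(\zeta)$ is a polynomial for some integer $\ell$.

We assume $\kappa\ge0$, and let $\pi=\pi(\tau,s)$ be the unitary representation on the Hilbert space $\cH$ defined by the form. The eigenvalues of $\kappa(\zeta)$ are constant. So $\cH$ is a quotient of $\dot H^{-\alpha}(\R^d,W)$, and $f\mapsto F_f$ is an equivariant isomorphism onto a closed subspace $\cE\subset\dot H^\alpha(\R^d,W)$. The space $\cE_c=\cE\cap C_c^\infty$ contains $P(D)C_c^\infty$, and is dense in $\cE$.

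If $\kappa>0$ we call $\pi$ a \emph{complementary series}. Then $\cH=\dot H^{-\alpha}$ and $\cE=\dot H^\alpha$.

Densities concentrated near a point outside a compact set $E$ give vectors $v_1,\dots,v_{\dim W}\in V$ whose potentials form a basis of $W$ at each point of $E$.

We use the following classification \cite{Hi,BB}. A non-trivial, non-tempered irreducible unitary representation of $SO_0(n,1)$ is the restriction of some $\pi(\tau,s)$ with $J=\pm1$ and $\tau|_{SO(d)}$ irreducible. The highest weight of $\tau$ has $i<d/2$ non-zero entries. Either $i<s<d/2$ and $\pi$ is a complementary series, or $s=i\ge1$ and $\pi$ is its \emph{end}. For $\tau=\wedge^i$ the end is $A_i(n)$.

\subsection{Subgroups}
Let $L\subset G$ be closed and non-elementary. Let $\Lambda$ be its limit set. The conical limit set $\Lambda_c$ consists of the points $x$ to which a sequence in $Lo$ converges inside some $\cC_A(x)$. We always assume that $\Rh^m$ is the smallest sphere containing $\Lambda$, so that $L\subset G_m$ and $\delta\le m$. We call $L$ \emph{full} if $m=d$.

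A connected non-elementary subgroup of $\Mob(m)$ which preserves no proper subsphere is the identity component $\Mob(m)^0$ \cite[\S4.4]{CG}. By the Levi decomposition, the Zariski closure $\bar L$ therefore contains $\Mob(m)^0$. Thus $\bar L=\Mob(m)^0M_L$, where $M_L=\bar L\cap M\supset SO(m)$.

The image of $L$ in $\Mob(m)$ is closed, and its Lie algebra is an ideal. So either this image is discrete, or it contains $\Mob(m)^0$ and $\delta=m$. In both cases $L$ is unimodular.

The quantities $gx$, $|g'(x)|$ and $\tau(\theta(g,x))$ are rational in $g$. Hence polynomial identities between them extend from $L$ to $\bar L$, wherever they are defined.

\subsection{The space $\cD_L$}
For $z=(x,t)$ put
\begin{align*}
\Phi_F(z)&=\int|F(y)|\Big(\frac t{t^2+|y-x|^2}\Big)^{d-s}dy\\
&=t^s\int|F(x+ty)|(1+|y|^2)^{s-d}dy.
\end{align*}
Then $\Phi_{gF}(gz)=\Phi_F(z)$, and $\Phi_F$ varies by a bounded factor on unit balls. For $v\in V$,
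\begin{equation}\label{coef}
|(F,gv)|\lesssim\Phi_F(go),\qquad\Phi_{F_v}(go)\lesssim e^{-s|g|}.
\end{equation}
If $F$ is integrable with compact support, and $z$ stays outside a neighbourhood of that support in the closed half space, then
\begin{equation}\label{far}
\Phi_F(z)\lesssim e^{-(d-s)\dist(o,z)}.
\end{equation}
Let $\cD_L$ be the invariant space of those $f\in\cH$ with $\int_L\Phi_{F_f}(go)^2dg<\infty$. Equivalently, $\Phi_{F_f}$ is square summable on a maximal $1$-separated subset of $Lo$.

\begin{lemma}\label{sub}
The representation of $L$ on $\overline{\cD_L}$ is subregular. If $\int_Le^{-2s|g|}dg<\infty$, then $\overline{\cD_L}=\cH$.
\end{lemma}

\begin{proof}
For $v\in V$, the map sending $f$ to the function $g\mapsto\langle f,gv\rangle$ is a closed, densely defined, equivariant operator from $\overline{\cD_L}$ to $L^2(L)$. The partial isometries in the polar decompositions of these operators are equivariant, and have no common kernel. This proves the first claim. The second follows from \eqref{coef}.
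\end{proof}

\subsection{Measures and boundary values}
A compactly supported positive measure $\mu$ on $\R^d$ is \emph{admissible} if $\mu(B(x,r))\lesssim r^\beta$ for some $\beta>2s$. Then $\int|x-y|^{-2s}d\mu(y)$ is bounded. By Schur's test, $\varphi\mapsto\varphi\mu$ is bounded from $L^2(\mu,W)$ to $\dot H^{-\alpha}$, hence to $\cH$. Inner products of such vectors are absolutely convergent double integrals of $\cK$. Dually, each $F\in\dot H^\alpha$ has a trace in $L^2(\mu,W)$.

If $\varphi$ vanishes near $g^{-1}\infty$, then $g(\varphi\mu)$ is the image under $g$ of the measure $|g'|^s\tau(\theta(g,\cdot))\varphi\mu$. Such $\varphi$ are dense in $L^2(\mu,W)$.

Let $\cH_L$ be the closed span of all $\varphi\mu$ with $\mu$ admissible and carried by $\Lambda_c$. It is $L$-invariant.

\begin{lemma}\label{fatou}
Let $\mu$ be admissible, $f\in\cH$ and $v\in V$. Put $U_g=\tau(\theta_g)J^{-1}$. For $\mu$-almost every $x$,
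\begin{equation}\label{asym}
\lambda_g^{-s}\langle f,gv\rangle-(F_f(x),U_gF_v(\eta_g))\to0
\end{equation}
as $go\to x$ in a cone with $\eta_g$ bounded. Moreover $\cH_L\perp\cD_L$.
\end{lemma}

\begin{proof}
Write $F=F_f$, and let $I_\alpha$ be the Riesz potential. We have $|F|\le I_\alpha h$ with $h\ge0$ and $\|h\|_2\lesssim\|F\|_{\dot H^\alpha}$. On $\cC_A(x)$, the function $t^{-s}\Phi_F$ is bounded by a constant times the Hardy--Littlewood maximal function of $F$ at $x$, hence by a constant times $I_\alpha h(x)$. By duality, $\|I_\alpha h\|_{L^2(\mu)}\lesssim\|h\|_2$. Approximating $F$ by test functions, we find that for $\mu$-almost every $x$,
\begin{equation}\label{leb}
t^{-s}\Phi_{F-F(x)}(z)\to0\quad\text{as $z\to x$ in a cone.}
\end{equation}
The Bruhat decomposition gives $\int gv=\lambda_g^sU_gF_v(\eta_g)$. So \eqref{coef} and \eqref{leb} imply \eqref{asym}.

Now let $f\in\cD_L$, and let $\mu$ be carried by $\Lambda_c$. Let $z_i=(x_i,t_i)$ be a maximal $1$-separated subset of $Lo$. By \eqref{leb}, almost every $x$ with $F(x)\ne0$ lies, for some positive integer $A$, in infinitely many balls $B(x_i,At_i)$ with $t_i\le1$ and $t_i^s\le A\Phi_F(z_i)$. For fixed $A$, the sum of the measures of these balls is $\lesssim\sum\Phi_F(z_i)^2<\infty$. By the Borel--Cantelli lemma, $F=0$ almost everywhere for $\mu$.
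\end{proof}

\subsection{Intertwining operators are local}
The next lemma is used in two settings. Let $\cH'$ be a unitary representation of $L$, and $V'$ a dense subspace of countable dimension. Let $\mu^\pm$ be non-zero finite measures with compact supports in $\R^d$, and $Z$ a finite dimensional Hilbert space. Let $f\mapsto F_f$ be bounded from $\cH'$ to $L^2(\mu^\pm,Z)$. Assume the following.
\begin{enumerate}
\item[(a)] The $F_v$, $v\in V'$, are continuous, and their values span $Z$ at every point of the supports.
\item[(b)] Formula \eqref{asym} holds for $\mu^\pm$, for $g\in L$, $f\in\cH'$ and $v\in V'$. The $U_g$ lie in a compact subset of $GL(Z)$, and $U_{g^{-1}}=U_g^*$.
\item[(c)] There is an $A$ with this property: for all sets $E^\pm$ of positive $\mu^\pm$-measure, there are $g_k\to\infty$ in $L$ with $g_k^{\pm1}o\in\cC_A(E^\pm)$.
\end{enumerate}

\begin{lemma}\label{local}
If $T$ is a bounded operator commuting with $L$, there is a measurable function $b$, with values in $\End(Z)$, such that $F_{Tf}=bF_f$ almost everywhere for $\mu^+$, for all $f\in\cH'$.
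\end{lemma}

\begin{proof}
Let $f$ run through the images under $T$ and $T^*$ of a basis of $V'$, and $v$ through that basis. By the theorems of Egorov and Lusin, there are compact sets $E^\pm$ of positive measure on which each $F_f$ is continuous and each limit \eqref{asym} is uniform. We may choose $E^+$ inside any given set of positive measure.

Take $g_k$ as in (c). Along a subsequence, the vertices of the cones converge to $\xi\in E^+$ and $\eta\in E^-$, and $U_{g_k}\to U$. Multiply the identity
\begin{equation}\label{swap}
\langle Tw,g_kv\rangle=\overline{\langle T^*v,g_k^{-1}w\rangle}
\end{equation}
by $\lambda_{g_k}^{-s}$ and pass to the limit. We get
\[(F_{Tw}(\xi),UF_v(\eta))=(F_w(\xi),UF_{T^*v}(\eta))\qquad(v,w\in V').\]
By (a), $F_w(\xi)=0$ implies $F_{Tw}(\xi)=0$. Every set of positive measure contains such a point $\xi$, so this implication holds for almost every $\xi$. It defines $b(\xi)$, and the formula extends from $V'$ to $\cH'$ by continuity.
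\end{proof}

\section{Subgroups with $\delta>2s$}

In this section $2s<\beta<\delta$.

\subsection{A measure on the conical limit set}
We use a two-sided form of the construction of Bishop and Jones \cite{BJ}.

\begin{lemma}\label{schottky}
There are disjoint closed balls $D^\pm$, a number $q<1$, and $g_1,\dots,g_N\in L$ with $Nq^\beta\ge1$, such that:
\begin{enumerate}
\item the sets $g_i^{\pm1}(\Rh^d\setminus D^\mp)$, $1\le i\le N$, lie in $D^\pm$ at mutual distances at least $q$;
\item $g_i^{\pm1}$ multiplies distances in $D^\pm$ by factors between $q$ and $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta<\beta'<\beta''<\delta$. By compactness there is a pair of boundary points $(\xi,\eta)$ such that $\int e^{-\beta''|g|}dg$ diverges on the set of $g\in L$ with $(go,g^{-1}o)$ in any given neighbourhood of $(\xi,\eta)$. Translating on both sides by elements of $L$, we may assume that $\xi,\eta$ are finite and distinct. Let $D^\pm$ be disjoint balls of radius $2r$ about them. For arbitrarily small $\lambda$, the set
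\[\{g\in L:\ \lambda\le\lambda_g\le2\lambda,\ |\xi_g-\xi|<r,\ |\eta_g-\eta|<r\}\]
has Haar measure at least $\lambda^{-\beta'}$.

Choose a maximal subset $\{g_i\}$ of it in which the $\xi_{g_i}$ are $(1+4/r)\lambda$-separated, and so are the $\eta_{g_i}$. By \eqref{distance} and unimodularity, each $g_i$ excludes a set of bounded measure. So $N\gtrsim\lambda^{-\beta'}$. The map $g_i$ sends the exterior of $D^-$ into $B(\xi_{g_i},2\lambda/r)$, and multiplies distances in $D^+$ by factors comparable to $\lambda$. The inverses behave symmetrically. Take $q=c\lambda$, with $c$ small and fixed, and then $\lambda$ small.
\end{proof}

An infinite word $g_{i_1}g_{i_2}\cdots$ determines the point $\xi=\bigcap_kg_{i_1}\cdots g_{i_k}D^+$. Let $\mu=\mu^+$ be the law of this point for independent uniform letters. Define $\mu^-$ in the same way from the $g_i^{-1}$.

Distinct words of length $k$ map $D^+$ to sets at distance at least $q^k$, each of measure $N^{-k}\le q^{k\beta}$. Hence $\mu^+$, and likewise $\mu^-$, is admissible. A word $g$ of length $k$ has $\xi_g\in D^+$, $\eta_g\in D^-$ and $q^k\lesssim\lambda_g\lesssim2^{-k}$. For large $k$, $go$ lies in a cone of fixed aperture over every point of $gD^+$. So the support of $\mu$ lies in $\Lambda_c$.

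Condition (c) of Lemma \ref{local} holds. Indeed, take a random word $g$ of length $k$, and extend $g$ and $g^{-1}$ independently to infinite words, with points $\xi$ and $\eta$. Up to an arbitrarily small error, each of the events $\xi\in E^+$ and $\eta\in E^-$ depends on boundedly many letters at its own end of $g$. So the probability of both tends to $\mu^+(E^+)\mu^-(E^-)>0$. Conditions (a) and (b) hold for $\cH$ and a suitable $V'\subset V$, by \S2.2 and Lemma \ref{fatou}.

Let $\cH^0\subset\cH_L$ be the closed span of the vectors $g(\varphi\mu)$, with $g\in L$ and $\varphi\in L^2(\mu,W)$. It is non-zero.

\subsection{The commutant}

\begin{proposition}\label{comm}
\begin{enumerate}
\item If $T$ is a bounded operator on $\cH$ commuting with $L$, there is a constant $a\in\End_{M_L}(W)$ with $T(\varphi\mu)=(a\varphi)\mu$ for all $\varphi$. In particular, $\cH^0$ is a finite sum of irreducible representations.
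\item Every tempered subrepresentation of $\pi|_L$ is orthogonal to $\cH^0$.
\item If $s<s'<\beta/2$, the image of any $L$-map from $\pi(\tau',s')$ to $\pi$ is orthogonal to $\cH^0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Apply Lemma \ref{local} to $T^*$ and $T$. The resulting functions lie in $L^2(\mu)$, as one sees by testing on the vectors $v_i$ of \S2.2. By duality, $T(\varphi\mu)=(a\varphi)\mu$ and $T^*(\varphi\mu)=(a'\varphi)\mu$ for bounded $\varphi$, with matrix functions $a,a'\in L^2(\mu)$.

Write out the identity $\langle Tg(\varphi\mu),\psi\mu\rangle=\langle g(\varphi\mu),T^*(\psi\mu)\rangle$ as a double integral. For $\mu\otimes\mu$-almost every $(x,y)$ we obtain
\[J\tau(R_{x-gy}\theta(g,y))\,a(y)=a'(x)^*J\tau(R_{x-gy}\theta(g,y)),\]
for all $g$ in a countable dense subgroup of $L$. By \S2.3 this holds for all $g\in\bar L$ with $gy\ne x,\infty$.

Take $g(z)=x+e+\theta(z-y)$, with $e\in\R^m$ a fixed unit vector and $\theta\in M_L$. Then
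\[\tau(R_e\theta)a(y)\tau(R_e\theta)^{-1}=J^{-1}a'(x)^*J.\]
So $a(y)$ commutes with $M_L$ and is independent of $y$. Since $a$ determines $T$ on $\cH^0$, the commutant of $L$ on $\cH^0$ is finite dimensional.

(2) Let $\Sigma$ be the sum of the left translations by $g_1,\dots,g_N$ on $L^2(L)$. Let $Y=\{h\in L:h\infty\notin D^-\}$. The sets $g_iY$ are disjoint subsets of $Y$, and the sets $g_i^{-1}Y^c$ are disjoint subsets of $Y^c$. So $\Sigma$ is block triangular, with diagonal blocks of norm at most $\sqrt N$. Hence $\|\Sigma^k\|\lesssim kN^{k/2}$.

Let $f$ lie in a tempered subrepresentation. Inserting unimodular coefficients does not increase this bound for $\Sigma^k$. Therefore the average of $\lambda_g^{-s}|\langle f,gv\rangle|$ over the words of length $k$ is $\lesssim k(Nq^{2s})^{-k/2}$, which is summable in $k$. So $\lambda_g^{-s}\langle f,gv\rangle\to0$ along the prefixes of almost every infinite word. By \eqref{asym}, $F_f=0$ almost everywhere for $\mu$.

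(3) Repeat the proof of Lemma \ref{local} for such a map $T$. The right side of \eqref{swap} is now $O(\lambda_{g_k}^{s'})$. So $F_{Tw}=0$ almost everywhere for $\mu$.
\end{proof}

\subsection{A Hardy inequality}
The principle used here is that uniform thickness of a set gives a Hardy inequality for functions vanishing on it; compare \cite{Le}. In our case the group supplies the uniformity.

\begin{lemma}\label{square}
Let $(x_i,t_i)$ be sparse. Let $\psi_i$ be $W$-valued measures which annihilate all polynomials of degree at most $[\alpha]$, and which satisfy
\[|\psi_i|(B(y,r))\lesssim r^\beta(1+|y|)^{-d-2\alpha}\qquad(r\le1)\]
uniformly in $i$. Put $X_i(F)=\int(F(x_i+t_iy),d\psi_i(y))$. Then
\[\sum_it_i^{2s}|X_i(F)|^2\lesssim\|F\|_{\dot H^\alpha}^2.\]
\end{lemma}

\begin{proof}
Each $X_i$ is continuous on $\dot H^\alpha$, so we may assume $\widehat F\in C_c^\infty(\R^d\setminus0)$. Rescaling the $\psi_i$ by bounded factors, we may assume that every $t_i$ is a power of $2$. Let $I_l=\{i:t_i=2^{-l}\}$. Let $F=\sum F_j$ be a Littlewood--Paley decomposition.

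The function $F_j$ is reproduced by convolution with a Schwartz kernel at scale $2^{-j}$. So if a measure $\varpi$ gives mass at most $c$ to each ball of radius $2^{-j}$, then
\begin{equation}\label{pp}
\int|\nabla^kF_j|^2d\varpi\lesssim c\,2^{j(d+2k)}\|F_j\|_2^2.
\end{equation}

Suppose $j\ge l$. Let $\varpi$ be the sum over $i\in I_l$ of the images of $|\psi_i|$ under $y\mapsto x_i+t_iy$. Then $c\lesssim2^{(l-j)\beta}$. The Cauchy--Schwarz inequality and \eqref{pp} give
\[2^{-ls}\|X_i(F_j)\|_{\ell^2(I_l)}\lesssim2^{-(j-l)(\beta/2-s)}\,2^{j\alpha}\|F_j\|_2.\]

Suppose $j<l$. Choose $\vartheta$ with $\alpha<\vartheta<\min([\alpha]+1,2\alpha)$. In $X_i(F_j)$, subtract from $F_j$ its Taylor polynomial of degree $[\alpha]$ at $x_i$. Fix $p\in\Z^d$, and let $y_i$ be any points of the unit cube at $p$. For each $r\in[0,1]$, \eqref{pp} gives
\[\|\nabla^kF_j(x_i+rt_iy_i)\|_{\ell^2(I_l)}\lesssim2^{jk}2^{ld/2}\|F_j\|_2.\]
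Put $h=2^{j-l}(1+|p|)$. By Taylor's formula, the $\ell^2(I_l)$ norm of the remainders at the $y_i$ is
\[\lesssim\min(h^{[\alpha]+1},1+h^{[\alpha]})\,2^{ld/2}\|F_j\|_2\lesssim h^\vartheta2^{ld/2}\|F_j\|_2.\]
The cube has $|\psi_i|$-mass $\lesssim(1+|p|)^{-d-2\alpha}$. Summing over $p$, we get
\[2^{-ls}\|X_i(F_j)\|_{\ell^2(I_l)}\lesssim2^{-(l-j)(\vartheta-\alpha)}\,2^{j\alpha}\|F_j\|_2.\]
The lemma follows from these two bounds and Young's inequality on $\Z$.
\end{proof}

\begin{proposition}\label{hardy}
If $L$ is full, then $\cH^0=\cH_L$ and $\cH_L^\perp=\cD_L$.
\end{proposition}

\begin{proof}
By Lemma \ref{fatou} it suffices to show that $(\cH^0)^\perp\subset\cD_L$.

Fix $k_0\in K$. Consider the measures $k_0h(\varphi\mu)$, with $h\in L$ and $\varphi$ bounded and vanishing near $(k_0h)^{-1}\infty$. We claim that their moments of order at most $[\alpha]$ span the space of all such moments. Otherwise a non-zero polynomial vanishes at the finite points of $k_0Lx$, for $x$ in the support of $\mu$. It then vanishes at the finite points of $k_0\bar Lx=\Rh^d$, which is absurd.

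A basis chosen among these measures remains a basis when $k_0$ is replaced by a nearby $k$. Since $K$ is compact, for every $k\in K$ and every bounded set of prescribed moments we can realise those moments by measures in $k\cH^0$. Their supports are uniformly bounded, and so are their constants in the estimate by $r^\beta$.

Let $f\perp\cH^0$ and $F=F_f$. Let $z_i=h_io=(x_i,t_i)$, $h_i\in L$, be a maximal $1$-separated subset of $Lo$. Then
\[\Phi_F(z_i)=t_i^s\int(F(x_i+t_iy),\psi_i^0(y))dy\]
for a density $\psi_i^0$ with $|\psi_i^0(y)|\le(1+|y|^2)^{s-d}$. Choose a measure $\psi_i^1\in k_{h_i}\cH^0$ as above, with the same moments as $\psi_i^0$. Since $b_{h_i}\psi_i^1\in\cH^0$, it is orthogonal to $f$. So $\Phi_F(z_i)=t_i^sX_i(F)$ for $\psi_i=\psi_i^0-\psi_i^1$. Lemma \ref{square} gives $f\in\cD_L$.
\end{proof}

Suppose that $L$ is full and $\pi$ is a complementary series. Multiplication by $a\in\End_{M_L}(W)$ is then bounded on $\cH=\dot H^{-\alpha}$ and commutes with $\bar L$. By Propositions \ref{comm} and \ref{hardy}, $\End_L(\cH_L)\simeq\End_{M_L}(W)$. Hence
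\begin{equation}\label{dec}
\cH_L\simeq\bigoplus_{\tau'}[\tau|_{M_L}:\tau']\,\sigma_L(\tau',s).
\end{equation}
Here $\sigma_L(\tau',s)$ is the closed span of the $\varphi\mu\in\cH_L$ with $\varphi$ valued in a copy of $\tau'$. These representations are irreducible and non-tempered. They are inequivalent for different $\tau'$, and also for different $s$ by Proposition \ref{comm}(3). Applying \eqref{dec} to a direct sum shows that they do not depend on the ambient $\tau$.

\section{Subgroups with $\delta=2s$}

In this section $\delta=2s$, and the image of $L$ in $\Mob(m)$ is discrete. Then $Lo$ is sparse.

\subsection{The Patterson--Sullivan measure}
Let $\nu_o$ be a conformal measure of dimension $\delta$ on $\Lambda$, seen from $o$ \cite{Su,Ni}. For $k\in K\cap G_m$, let $\nu^k$ be the restriction to $\R^d$ of $(1+|x|^2)^\delta k_*\nu_o$. Put $\nu=\nu^1$. The measure $\nu^k$ satisfies $d\nu^k(gx)=|g'(x)|^\delta d\nu^k(x)$ for $g\in kLk^{-1}$. For $g\in L$ and $\phi\in C_c(\R^d)$,
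\begin{equation}\label{conf}
\int\phi\Big(\frac{x-x_g}{t_g}\Big)d\nu(x)=t_g^\delta\int\phi\,d\nu^{k_g}.
\end{equation}
The $\nu^k$ are non-zero and depend continuously on $k$. So \eqref{conf} gives Sullivan's shadow lemma: for each large fixed $r$,
\begin{equation}\label{shadow}
\nu(B(x_g,rt_g))\asymp t_g^\delta\qquad(g\in L).
\end{equation}

The next lemma says, in the terminology of \cite{JN}, that $\nu^k$ is not reflectionless for $\cK$.

\begin{lemma}\label{elliptic}
Suppose that $\pi$ is a complementary series, or that $\delta<m$. Then for each $k\in K\cap G_m$, the map $\Psi\mapsto\int\Psi\,d\nu^k$ from $\cE_c$ to $W$ is onto.
\end{lemma}

\begin{proof}
For a complementary series $\cE_c=C_c^\infty$, and the claim is clear. Suppose $\delta<m$. Conjugating $L$, we may assume $k=1$. Suppose that $\int(\Psi,w)d\nu=0$ for some $w\ne0$ and all $\Psi\in\cE_c$.

Let $g\in L$. If $\Psi\in\cE_c$ vanishes near $g^{-1}\infty$, then $g\Psi\in\cE_c$. Changing variables, we get $\int(\Psi,\varphi_g)d\nu=0$, where
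\[\varphi_g(x)=|g'(x)|^s\tau(\theta(g,x))^{-1}w.\]
Thus $P(D)(\varphi_g\nu)=0$ away from $g^{-1}\infty$. Write $\zeta=(\zeta',\zeta'')\in\R^m\times\R^{d-m}$ and $P(\zeta)=\sum_aP_a(\zeta')\zeta''^a$. Since $\nu$ is carried by $\R^m$, we obtain on $\R^m\setminus\{g^{-1}\infty\}$ the equations
\begin{equation}\label{pde}
P_a(D')(\varphi_g\nu)=0\qquad\text{for all }a.
\end{equation}

Fix $x\in\R^m$. By \S2.3, the vectors $\varphi_g(x)$ with $g\in L$ and $gx\ne\infty$ span the $M_L$-module $W_1$ generated by $w$. Suppose that $P_a(\zeta')W_1=0$ for some $\zeta'\ne0$ and all $a$. The polynomial $P$ is even, homogeneous and $SO(m)$-equivariant, so then $P(\zeta)W_1=0$ for all $\zeta$. This gives $\cK w=0$, which is false.

Hence for every $\zeta'\ne0$, some component of \eqref{pde} is a scalar equation for $\nu$ which is non-characteristic at $(x,\zeta')$. By \cite[Theorem 8.3.1]{Ho}, the wave front set of $\nu$ is empty. So $\nu$ has a smooth density on $\R^m$. As $\delta<m$, this contradicts \eqref{shadow} when $go$ tends to a finite limit point.
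\end{proof}

\subsection{Construction of square integrable vectors}

\begin{proposition}\label{descent}
Under the hypothesis of Lemma \ref{elliptic}, $\cD_L$ is dense in $\cH$.
\end{proposition}

\begin{proof}
By Lemma \ref{elliptic} and compactness, there is a finite dimensional subspace of $\cE_c$ which contains, for all $k\in K\cap G_m$ and $w\in W$, a function $\Psi_{k,w}$ of norm $\lesssim|w|$ with $\int\Psi_{k,w}d\nu^k=w$. Take $r$ so large that all these are supported in $B(0,r)$, and that \eqref{shadow} holds.

Let $F_0\in\cE_c$ be supported in $B(0,r_0)$, and let $\epsilon>0$ be small. Implied constants may depend on $F_0$, but not on $\epsilon$. Let $z_i=h_io=(x_i,t_i)$, $i\in I$, be the points of $Lo$ with $t_i\le1$ and $|x_i|\le r_0+2r+1$. Let $I_l$ be the finite set of $i$ with $2^{-l-1}<t_i\le2^{-l}$. Put $B_i=B(x_i,rt_i)$. The balls of one level $l$ have bounded overlap.

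Define $F_l\in\cE_c$ inductively. For $i\in I_l$ put
\[w_i=F_l(x_i),\qquad\Psi_i(x)=\Psi_{k_{h_i},w_i}\Big(\frac{x-x_i}{t_i}\Big),\qquad F_{l+1}=F_l-\epsilon\sum_{i\in I_l}\Psi_i.\]
All the $F_l$ are supported in $B(0,r_0+2r)$. By \eqref{conf}, $\int\Psi_id\nu=t_i^\delta w_i$. Let $S_N$ be the sum of $t_i^\delta|w_i|^2$ over the levels $l\le N$.

\emph{Step 1: oscillation.} Write $j\succ i$ if $j$ has an earlier level than $i$ and $x_i\in2B_j$. Put $F^{(i)}=F_0-\epsilon\sum_{j\succ i}\Psi_j$. For $i\in I_l$ we have $F_l=F^{(i)}$ on $B_i$. Fix $0<\vartheta<\min(1,2\alpha)$. Since $\min(1,h)\le h^\vartheta$,
\begin{equation}\label{osc}
\begin{split}
|F^{(i)}(x_i+t_iy)-w_i|&\lesssim\omega_i|y|^\vartheta,\\
\text{where}\quad\omega_i&=t_i^\vartheta+\epsilon\sum_{j\succ i}(t_i/t_j)^\vartheta|w_j|.
\end{split}
\end{equation}
There are boundedly many $j\succ i$ in each level. So
\[\omega_i^2\lesssim t_i^{2\vartheta}+\epsilon^2\sum_{j\succ i}(t_i/t_j)^\vartheta|w_j|^2.\]
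By \eqref{shadow}, the sum of $t_i^\delta$ over one level is bounded. The sum over those $i\prec j$ in one level is $\lesssim\nu(3B_j)\lesssim t_j^\delta$. Therefore
\begin{equation}\label{oscsum}
\sum_{l\le N}\sum_{i\in I_l}t_i^\delta\omega_i^2\lesssim1+\epsilon^2S_N.
\end{equation}

\emph{Step 2: the decreasing quantity.} Let $Q_l=\int|F_l|^2d\nu$. By \eqref{osc},
\[\int(F_l,\Psi_i)d\nu=t_i^\delta|w_i|^2+O(t_i^\delta\omega_i|w_i|).\]
Expanding the square and using bounded overlap, we get
\[Q_{l+1}\le Q_l-\epsilon\big(\tfrac32-C\epsilon\big)\sum_{i\in I_l}t_i^\delta|w_i|^2+C\epsilon\sum_{i\in I_l}t_i^\delta\omega_i^2.\]
Sum over $l\le N$, and use \eqref{oscsum} and $Q_{N+1}\ge0$. For small $\epsilon$ we obtain
\begin{equation}\label{key}
\sum_{i\in I}t_i^\delta|w_i|^2\lesssim1/\epsilon.
\end{equation}

\emph{Step 3: convergence.} Let $G_l=\sum_{I_l}\Psi_i$ and $a_l^2=\sum_{I_l}t_i^\delta|w_i|^2$. Since $\delta=d-2\alpha$, bounded overlap gives $\|G_l\|_{\dot H^c}\lesssim2^{(c-\alpha)l}a_l$ for integers $c\ge0$. By interpolation this holds for all $c\ge0$. For $l\le l'$, therefore,
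\[|\langle G_l,G_{l'}\rangle_{\dot H^\alpha}|\le\|G_l\|_{\dot H^{2\alpha}}\|G_{l'}\|_2\lesssim2^{-\alpha(l'-l)}a_la_{l'}.\]
By \eqref{key}, $F_l$ converges in $\cE$ to some $F$, and $\|F-F_0\|^2\lesssim\epsilon^2\sum a_l^2\lesssim\epsilon$.

\emph{Step 4: square summability.} Let $i,j\in I$, and suppose that $j\succ i$ fails. Then $t_j\le2t_i$ or $x_i\notin2B_j$. In either case \eqref{distance} gives
\[\Phi_{\Psi_j}(z_i)\lesssim t_j^s|w_j|e^{-(d-s)\dist(z_i,z_j)}.\]
Together with \eqref{osc} and $\vartheta<2\alpha$, this yields
\[\Phi_F(z_i)\lesssim t_i^s(|w_i|+\omega_i)+\sum_{j\in I}e^{-(d-s)\dist(z_i,z_j)}t_j^s|w_j|.\]
The matrix in the last sum is bounded on $\ell^2$. This is Schur's test with the weight $t^{d/2}$, which applies because $d-s>d/2$. So $\Phi_F$ is square summable over $I$, by \eqref{oscsum} and \eqref{key}. It is square summable over the rest of $Lo$ by \eqref{far}, since $2(d-s)>\delta$.

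Thus $F$ is the potential of a vector in $\cD_L$. Let $\epsilon\to0$, and recall that $\cE_c$ is dense in $\cE$.
\end{proof}

\subsection{The exceptional case}

\begin{proposition}\label{exceptional}
Let $\pi$ be an end of a complementary series of $SO_0(n,1)$. Let $\Gamma$ be discrete, with $\delta=m=2s$ and $\sum_\Gamma e^{-m|\gamma|}=\infty$. Then $\Lambda=\Rh^m$, and $\pi|_\Gamma$ has an irreducible subrepresentation.
\end{proposition}

\begin{proof}
By the Hopf--Tsuji--Sullivan theorem \cite{Su,Ni}, $\Gamma$ acts conservatively and ergodically on $\Rh^m\times\Rh^m$ for Lebesgue measure. In particular $\Lambda=\Rh^m$.

Let $W'\subset W$ be the sum of the $SO(m)$-types whose highest weight has non-zero last entry. The highest weight of $\tau$ has $s=m/2$ non-zero entries, so $W'\ne0$. The space $W'$ is invariant under $M\cap G_m$. A reflection $R_x$, $x\in\R^m$, takes each type in $W'$ to a different type. The mean of $\tau(R_x)$ over the unit sphere of $\R^m$ commutes with $SO(m)$, and hence vanishes on $W'$.

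Consequently $|x|^{-m}\tau(R_x)$ defines a Calder\'on--Zygmund operator $\cS$ on $\cL=L^2(\R^m,W')$. Its maximal truncation $\cS^\sharp$ is bounded on $L^2$ \cite[Chapter II]{St}. The action of $G_m$ on potentials is unitary on $\cL$.

\emph{Step 1: a non-zero intertwining map $\cH\to\cL$.} For $y\in\R^{d-m}\setminus0$, the kernel $\cK(x,y)-1_{|x|>|y|}\cK(x,0)$ has bounded norm in $L^1(\R^m,dx)$, by homogeneity. So if $\chi_\epsilon$ is an approximate identity on $\R^{d-m}$ and $\varphi\in C_c^\infty(\R^m,W')$, then $\|\varphi\otimes\chi_\epsilon\|_\cH\lesssim\|\varphi\|_2$ uniformly in $\epsilon$. Hence
\[\Big|\int_{\R^m}(F_v,\varphi)\Big|\lesssim\|v\|\,\|\varphi\|_2\qquad(v\in V).\]
Thus the $W'$-component of $F_v|_{\R^m}$ defines a bounded non-zero $G_m$-map $\cH\to\cL$. By polar decomposition, it now suffices to show that $\cL|_\Gamma$ is a finite sum of irreducible representations.

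\emph{Step 2: Lemma \ref{local} applies to $\cL$.} Let $\mu^\pm$ be Lebesgue measure on two disjoint closed balls in $\R^m$. Put
\[Z=W'\oplus W',\quad F_f=(f,\cS f),\quad U_g=\begin{pmatrix}0&\tau(\theta_g)\\ \tau(\theta_g)&0\end{pmatrix}.\]
Let $V'$ be spanned by a countable dense subset of $C_c^\infty$. Condition (a) is clear. For (b), start from
\[\lambda_g^{-m/2}\langle f,gv\rangle=\int|y-\eta_g|^{-m}\big(f(gy),\tau(\theta_gR_{y-\eta_g})v(y)\big)dy.\]
Suppose first that $f\in C_c^\infty$. On $|y-\eta_g|>\sqrt{\lambda_g}$ we may replace $f(gy)$ by $f(\xi_g)$, with error $O(\sqrt{\lambda_g})$. This region contributes $(f(\xi_g),\tau(\theta_g)\cS v(\eta_g))+o(1)$. After the substitution $y'=gy$, the remaining region likewise contributes $(\cS f(\xi_g),\tau(\theta_g)v(\eta_g))+o(1)$. This is \eqref{asym}.

For general $f$, write $v=v(\eta_g)1_{B(\eta_g,1)}+v_1$. The first part contributes the truncation of $\cS f$ at $\xi_g$ at radius $\lambda_g$, paired with $\tau(\theta_g)v(\eta_g)$. The second contributes at most a constant times
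\[\int_{|y'-\xi_g|>c\lambda_g}\lambda_g|y'-\xi_g|^{-m-1}|f(y')|dy'.\]
If $|x-\xi_g|\lesssim\lambda_g$, both are $\lesssim\cS^\sharp f(x)+f^*(x)$, where $f^*$ is the Hardy--Littlewood maximal function. So (b) follows by density.

For (c), conservativity gives $\gamma\to\infty$ in $\Gamma$ and points $x^\pm\in E^\pm$ with $\gamma x^\pm\in E^\pm$. All geodesics joining the two balls pass within a bounded distance of $o$. So $\gamma o$ lies near the geodesic $(\gamma x^-,\gamma x^+)$, and $\gamma^{-1}o$ lies near $(x^-,x^+)$, towards the opposite end. Hence $\gamma$ or $\gamma^{-1}$ is as required.

\emph{Step 3.} Let $\Pi_1,\dots,\Pi_N$ be non-zero, mutually orthogonal projections on $\cL$ commuting with $\Gamma$. The functions $b_i$ given by Lemma \ref{local} satisfy $b_i^2=b_i$ and $b_ib_j=0$ for $i\neq j$, almost everywhere. The essential union of the sets $\{f\ne0\}$, $f\in\Pi_i\cL$, is $\Gamma$-invariant, and so has full measure. Therefore $b_i\ne0$ almost everywhere. Hence $N\le\dim Z$, and $\cL|_\Gamma$ is a finite sum of irreducible representations.
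\end{proof}

\section{The Main Theorem and Corollaries}

The following lemma extends the Fourier transform computation of \cite{SV} to normal derivatives. For spherical representations, and for $\wedge^i$ with $m=d-1$, more precise results are in \cite{MO,We}.

\begin{lemma}\label{jets}
Let $\pi$ be a complementary series and $1\le m<d$. Then $\pi|_{G_m}$ is the direct sum of a subregular representation and of complementary series $\pi(\tau\otimes\Sym^j\C^{d-m},s+j)$ of $G_m$, for $0\le j<m/2-s$.
\end{lemma}

\begin{proof}
Let $\cN$ be the space of distributions in $\cH=\dot H^{-\alpha}$ supported on $\R^m$. Then $\cN^\perp$ is the closure of the vectors with potential in $C_c^\infty(\R^d\setminus\R^m)$. These lie in $\cD_{G_m}$ by \eqref{far}.

For $h\in\cN$ we have $\widehat h=\sum_a\widehat h_a(\zeta')\zeta''^a$, a finite sum. The substitution $\zeta''=|\zeta'|y$ gives
\[\|h\|^2\asymp\int|\zeta'|^{2s-m}\int\Big|\sum_a\widehat h_a(\zeta')|\zeta'|^{|a|}y^a\Big|^2(1+|y|^2)^{-\alpha}dy\,d\zeta'.\]
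So $h_a=0$ for $|a|\ge m/2-s$, and $\|h\|^2\asymp\sum_a\|h_a\|^2_{\dot H^{s+|a|-m/2}}$.

Let $\cN_j$ be the subspace with $h_a=0$ for $|a|>j$, and let $g\in G_m$. Apply the chain rule on the dense subspace where the $h_a$ are test functions vanishing near $g^{-1}\infty$. It shows that $g$ preserves $\cN_j$. It also shows that $g$ acts on
\[\cN_j/\cN_{j-1}=\dot H^{s+j-m/2}(\R^m,W\otimes\Sym^j\C^{d-m})\]
as on densities with data $\tau_j=\tau\otimes\Sym^j$ and $s+j$. In particular $\cN^\perp$ is invariant, and it is subregular by Lemma \ref{sub}.

It remains to identify the invariant inner product on $\cN_j/\cN_{j-1}$. By invariance under similarities it is given by a kernel $\cK_j(x-y)$, homogeneous of degree $-2(s+j)$ and smooth away from $0$. Put
\[J(x,y)=|x-y|^{2(s+j)}\tau_j(R_{x-y})\cK_j(x-y).\]
By \eqref{cov}, $J(gx,gy)=\tau_j(\theta(g,y))J(x,y)\tau_j(\theta(g,y))^{-1}$. Using the translations and the unipotent group fixing $y$, we see that $J$ is constant. It therefore commutes with $M\cap G_m$. It is Hermitian and invertible because the form is an inner product.
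\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A subregular representation of $G_m$ is subregular on $L$. By Lemma \ref{jets}, it remains to restrict to $L$ the complementary series $\pi_j$ of $G_m$ with exponents $s+j<m/2$. (If $m=d$, there is only $\pi_0=\pi$.) Note that $L$ is full in $G_m$.

If $2(s+j)>\delta$, then $\pi_j|_L$ is subregular by Lemma \ref{sub}. If $2(s+j)=\delta$, then $\delta<m$, so the image of $L$ in $\Mob(m)$ is discrete. Then $\pi_j|_L$ is subregular by Proposition \ref{descent}. If $2(s+j)<\delta$, Proposition \ref{hardy} and \eqref{dec} give the terms of index $j$, with a subregular complement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}]
In case (1) apply Proposition \ref{comm}(1). In case (2) apply Proposition \ref{exceptional}.

Suppose that neither holds. If $\sum e^{-2s|\gamma|}<\infty$, then $\pi|_\Gamma$ is subregular by Lemma \ref{sub}. Otherwise $\delta=2s$ and the series diverges. Since (2) fails, the first assertion of Proposition \ref{exceptional} shows that $\pi$ is a complementary series or that $\delta<m$. So $\pi|_\Gamma$ is subregular by Proposition \ref{descent}. Finally, the regular representation of an infinite discrete group has no irreducible subrepresentation.
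\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
The density condition in the theorem says that $\cH_\Gamma=\cH$.

Suppose first that $\Lambda\ne\Rh^d$. Then $\cH_\Gamma\ne\cH$. Choose a ball $U$ with pairwise disjoint $\Gamma$-translates. The map $f\mapsto((\gamma^{-1}F_f)|_U)_\gamma$, defined wherever this family lies in $\ell^2(\Gamma,L^2(U,W))$, is closed and equivariant. Its range is dense, as one sees from potentials in $C_c^\infty(U)$. By polar decomposition, $\rho$ contains $\ell^2(\Gamma)^{\oplus\infty}$. As $\rho$ is subregular, the two are equivalent.

Now suppose that $\Lambda=\Rh^d$. Then $\Gamma$ is Zariski dense in a group with trivial centre, so its non-trivial conjugacy classes are infinite. Its subregular representations are therefore classified by their von Neumann dimension. By the proof of Theorem \ref{main} and Lemma \ref{fatou}, $\rho$ acts on $\overline{\cD_\Gamma}=\cH_\Gamma^\perp$. We must show that $\dim_\Gamma\rho=\infty$ if $\cD_\Gamma\ne0$.

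Let $F\ne0$ be the potential of a vector in $\cD_\Gamma$, and let $U$ be a ball with $\int_U|F|>0$. Choose smooth functions $\chi_i\ge0$ with $\sum\chi_i\le1$, and with equality on $U$. Let their supports lie in $2U$, have diameter at most $\epsilon$, and have overlap bounded independently of $\epsilon$. Each $\chi_iF$ is the potential of some $f_i\in\cD_\Gamma$. Put $v_j=\chi_jF/|F|$, with value $0$ where $F=0$.

Consider the closed equivariant operator $\Theta f=(\langle f,\gamma v_j\rangle)_{\gamma,j}$ on $\overline{\cD_\Gamma}$, with values in a finite sum of copies of $\ell^2(\Gamma)$. Let $\Pi$ be the projection on the closure of its range, and let $e_j$ be the basis vector of index $(1,j)$. Then $\dim_\Gamma\rho\ge\sum\|\Pi e_j\|^2$. By the Cauchy--Schwarz inequality,
\[\dim_\Gamma\rho\ \ge\ \frac{\big(\sum_i|\langle\Theta f_i,e_i\rangle|\big)^2}{\sum_i\|\Theta f_i\|^2}\ \ge\ \frac{\big(\sum_i\int\chi_i^2|F|\big)^2}{\sum_\gamma\sum_j\big(\int\chi_j|\gamma^{-1}F|\big)^2}.\]
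The numerator is bounded below independently of $\epsilon$. For each $\gamma$, the inner sum in the denominator is $\lesssim\Phi_F(\gamma o)^2$, and it tends to $0$ with $\epsilon$. By dominated convergence the denominator tends to $0$. Hence $\dim_\Gamma\rho=\infty$.
\end{proof}

\begin{corollary}
Let $\Gamma\subset SO_0(n,1)$ be discrete and Zariski dense, and let $\pi$ be as in Theorem \ref{critical}. Then $\pi|_\Gamma$ is subregular if and only if $\delta\le2s$. If $\delta>2s$, it is the sum of one irreducible representation and a subregular one.
\end{corollary}

\begin{proof}
Here $m=d>2s$, so case (2) of Theorem \ref{critical} does not occur. For $\delta>2s$, apply Propositions \ref{comm} and \ref{hardy}, noting that $\tau$ is irreducible on $M_\Gamma=SO(d)$.
\end{proof}

\begin{corollary}
Let $\Gamma\subset SO_0(n,1)$ be convex cocompact and non-elementary, and let $1\le i<(n-1)/2$. Then $A_i(n)|_\Gamma$ has a discrete component if and only if the limit set has Hausdorff dimension greater than $2i$, or is a round sphere of dimension $2i$.
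\end{corollary}

\begin{proof}
For such a group, $\delta$ is the Hausdorff dimension of $\Lambda$, and the Poincar\'e series diverges at $\delta$ \cite{Su}. Apply Theorem \ref{critical} with $s=i$.
\end{proof}

\end{document}
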